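# Gibbs Sampling for Bayesian Community Detection in Heterogeneous Sparse Networks: Polynomial-Time Mixing at Every Non-critical Signal Strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bayesian community detection reports uncertainty through posterior samples, which are usually produced by a Gibbs sampler. For sparse networks with detectable communities, it has not been known whether this sampler converges in reasonable time. We consider a fixed collection of bounded-degree networks that share two communities and differ in density and signal strength. At every signal-to-noise ratio except the Kesten–Stigum threshold itself, we prove that the posterior satisfies a weak Poincaré inequality with polynomial constant and arbitrarily small polynomial error. Consequently, the single-site Gibbs sampler mixes in polynomial time, up to label switching, from almost every starting point drawn from the posterior. An annealed version, guided by a spectral estimate, needs no starting point and reaches total variation error $n^{-b}$ for any fixed $b$. The proof is a cavity recursion for the part of each label that the sampler has not yet forgotten.

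## 1 Introduction

A main reason to take a Bayesian approach to community detection is to quantify uncertainty in the labels (Nowicki and Snijders, 2001; Geng et al., 2019). Duan, Michailidis and Ding (2019) pursue this goal for heterogeneous collections of networks, through Laplacians with shared eigenvectors and network-specific eigenvalues. In this literature the reported uncertainty comes from Markov chain Monte Carlo, so it is valid only if the chain has converged. The issue matters most in sparse networks, where a positive fraction of the labels stays uncertain at any network size.

Point estimation in the sparse two-community block model is well understood. Estimates correlated with the truth exist, and can be computed, exactly above the Kesten–Stigum threshold (Decelle et al., 2011; Massoulié, 2014; Mossel et al., 2015, 2018). Stephan and Massoulié (2022) give an algorithm for several edge types. Above the threshold, however, the posterior is a frustrated Ising model in its ordered phase, and the usual criteria for rapid mixing fail.

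Existing guarantees cover other regimes. Zhuo and Gao (2021) prove rapid mixing when the signal is strong enough for exact recovery. For bounded degrees, Liu et al. (2024a) prove rapid mixing at high temperature. Liu et al. (2024b) deduce that a tempered chain finds a correlated labeling when the signal is large. For the dense Gaussian model, Bandeira et al. (2026) prove mixing given sufficiently strong side information. Montanari and Wu (2023) and Li (2026) construct samplers of a different kind for that model, the latter at every supercritical signal strength.

We prove polynomial mixing of the Gibbs sampler for the exact sparse posterior, at all fixed degrees and all signal strengths off the threshold. To our knowledge, this is new above the threshold even for a single network.

Several ingredients have earlier sources. Weak Poincaré inequalities are due to Röckner and Wang (2001), and Huang et al. (2025) use them to analyze annealing. Decomposing variance by revealing coordinates follows Anari et al. (2020) and Chen and Eldan (2022). One telescoping step is a dynamic version of the pinning lemma of Montanari (2008). The link between reconstruction on trees and relaxation times was developed by Montanari and Semerjian (2006). Irrelevance of the boundary on the tree was proved for one edge type by Abbe et al. (2021), in part, and by Yu and Polyanskiy (2022); we need a uniform contraction and prove it directly.

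Section 2 defines the model and the sampler, Section 3 gives the annealed algorithm, and Section 4 states the results. Section 5 discusses limitations. All proofs are in the supplementary materials.

## 2 The Multi-Network Block Model

We observe $S$ networks on the vertices $1,\dots,n$. The labels $\sigma\in\{\pm1\}^n$ are uniform. Given $\sigma$, the edge counts are independent, in the Poisson form of Karrer and Newman (2011):
$$A^{(s)}_{ij}\sim\mathrm{Poisson}\{d_s(1+\theta_s\sigma_i\sigma_j)/n\},\qquad i<j,\quad s=1,\dots,S .$$
The parameters $S$, $d_s>0$ and $\theta_s\in(-1,1)$ are fixed and known, with $\theta_1\ne0$. Networks may be assortative or disassortative. Their population Laplacians are, to leading order, spiked with the common eigenvector $\sigma$ and eigenvalues $1-\theta_s$. The signal-to-noise ratio is
$$\lambda=\sum_s d_s\theta_s^2,$$
and the Kesten–Stigum threshold is $\lambda=1$. For vectors of length $N$ we write $\langle v,v'\rangle=N^{-1}\sum_jv_jv_j'$ and $\|v\|^2=\langle v,v\rangle$.

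### 2.1 The Posterior Distribution

With $\kappa=\sum_sd_s\theta_s$, the posterior is
$$\pi(x)\propto\exp\Big(-\frac\kappa n\sum_{i<j}x_ix_j\Big)\prod_s\prod_{i<j}(1+\theta_sx_ix_j)^{A^{(s)}_{ij}} .$$
It is invariant under label switching, $x\mapsto-x$. A function of the labels is *even* if it has this invariance, that is, if it depends only on the partition.

### 2.2 Estimation of the Posterior Distribution

The Gibbs sampler redraws each label from its full conditional at rate one, so one unit of time is $n$ updates on average. Let $\mathbb E_i$ denote conditional expectation given all labels except the $i$th, and put
$$\mathcal L=\sum_i(I-\mathbb E_i),\qquad P_T=e^{-T\mathcal L},\qquad \mathcal E(f,g)=\pi(f\mathcal Lg),\qquad \mathcal E(f)=\mathcal E(f,f).$$
Let $\bar P_T$ be $P_T$ followed by multiplication by a uniform sign.

A distribution satisfies the weak Poincaré inequality $\mathrm{WP}(T,\alpha)$ if
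$$\mathrm{Var}(f)\le T\,\mathcal E(f)+\alpha\|f\|_\infty^2\quad\text{for all }f. \tag{1}$$
Differentiating $\mathrm{Var}(P_{T'}f)$ in $T'$ then gives
$$\|\nu P_{T'}-\pi\|_{TV}\le B\,(e^{-2T'/T}+\alpha)^{1/2}\quad\text{whenever }\nu\le B\pi. \tag{2}$$
If (1) holds for even $f$ and $\pi$ is invariant under label switching, then (2) holds for $\bar P_{T'}$.

## 3 Community Detection based on the Posterior Distribution

Adding the edges gradually would take the posterior through the critical point when $\lambda>1$. The following algorithm avoids that point by letting some edges act as weak external fields until they are added.

**Algorithm 1 (Annealed Gibbs sampler).**

1. Give each edge an independent uniform arrival time in $[0,1]$. If $\lambda<1$, go to step 4.
2. Fix $a_2\in(1/\lambda,1)$. From the edges arriving by time $a_2$, compute $\xi\in[-1,1]^n$ with $\langle\xi,1\rangle=0$ such that, with probability tending to one,
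$$|\theta_1\langle\xi,\sigma\rangle|=\beta+O(\sqrt{\log n/n}). \tag{3}$$
Here $\beta\in(0,1)$ is a constant. A spectral construction is given in the proof of Theorem 3.
3. Orient at random each edge of network 1 that arrives after time $a_2$. For an edge $j\to k$, attach to $j$ a *hint* $z\in\{\pm1\}$, drawn with mean $\xi_k$.
4. For $a\in[0,1]$, define
$$\pi_a(x)\propto e^{-\frac{a\kappa}n\sum_{i<j}x_ix_j}\prod_{\text{edges of time}\le a}(1+\theta_sx_ix_j)\prod_{\text{hints of time}>a}(1+\beta zx_j).$$
Draw $x$ from the product measure $\pi_0$. For $k=1,\dots,n$, run the Gibbs sampler of $\pi_{k/n}$ for time $T$. Return $x$ multiplied by a uniform sign.

Note that $\pi_1=\pi$. We call steps 1–3 the preprocessing.

## 4 Theoretical Results

In the three theorems, $\lambda\ne1$ and $b>0$ is arbitrary. The constant $C$ depends only on $b$ and the model, and $n$ is sufficiently large.

**Theorem 1 (Absence of bottlenecks).** *With probability at least $1-n^{-b}$ over the networks, every even function $f$ satisfies*
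$$\mathrm{Var}_\pi(f)\le n^C\mathcal E(f)+n^{-b}\|f\|_\infty^2 .$$

**Theorem 2 (Polynomial mixing of the Gibbs sampler).** *Let $T=n^C$. With probability at least $1-n^{-b}$ over the networks,*
$$\sum_x\pi(x)\,\|\bar P_T(x,\cdot)-\pi\|_{TV}\le n^{-b},$$
*and $\|\nu\bar P_T-\pi\|_{TV}\le n^{-b}$ for every initial distribution $\nu\le n^b\pi$.*

**Remark 1.** Given the networks, the true labeling has law $\pi$. A chain started at the truth therefore retains, after polynomial time, essentially no information about it beyond what is in the data.

**Theorem 3 (Sampling without a warm start).** *Run Algorithm 1 with $T=n^C$. With probability tending to one over the networks and the preprocessing, the law of the output is within $n^{-b}$ of $\pi$ in total variation.*

**Remark 2.** Posterior probabilities of events, such as two vertices sharing a community, can thus be estimated to any inverse polynomial additive accuracy in polynomial time.

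**Remark 3.** The theorems also hold for Bernoulli edges with the same means, if Algorithm 1 ends with a Gibbs run for the Bernoulli posterior. Indeed, on simple networks with $O(n)$ edges, the ratio of the Bernoulli and Poisson likelihoods is bounded above and below, uniformly in $\sigma$. Both the probability bounds and (1) transfer with a constant loss.

The proof measures the memory of the chain by the covariance between a label now and the same label after a time of order $T$. We delete a vertex and bound its memory by that of its neighbors, at a time that is shorter by a constant factor. This recursion is a contraction, so $O(\log n)$ steps give polynomially small memory at a polynomial time. The main difficulty is that the usual cavity errors, of order $1/n$, would be too large. We show that each error is instead proportional to a quantity that the recursion itself reduces.

## 5 Discussion

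The results concern the block model likelihood with two equally likely communities and known parameters. They do not cover the Gaussian likelihood or the Dirichlet process prior of Duan et al. (2019). We do not treat $\lambda=1$ or worst-case starting points, and the exponent $C$ is not optimized. The restriction to two symmetric communities enters most directly through Lemma 1. A corresponding contraction for more communities would be the natural next step.

## Supplementary Materials

### Auxiliary Systems

Fix $\beta\in(0,1)$. A *system* with parameters $(a,\gamma,N,t)$, where $n-\sqrt n\le N\le n$, has $N$ vertices with uniform labels. Its data are:

- edges with means $ad_s(1+\theta_s\sigma_i\sigma_j)/n$;
- at each vertex $j$, a Poisson number of hints of value $z=\pm1$, with mean $\gamma(1+\beta z\sigma_j)/2$;
- the labels of vertices $1,\dots,t$, which we call *pinned*.

From now on $\pi$ is the posterior of the system under discussion, and $m_j=\pi(\sigma_j)$. Variances, covariances and $\mathcal E$ refer to $\pi$. Pinned labels are not updated.

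The pair $(a,\gamma)$ ranges over a compact set $\mathcal P\subset[0,1]\times[0,\infty)$ that omits the critical point $(1/\lambda,0)$. All bounds are uniform over $\mathcal P$, which we enlarge slightly when needed. Let $\alpha_T\in[0,1]$ be the least $\alpha$ for which (1) holds, and define $\alpha_T^{\rm ev}$ likewise for even functions.

**Proposition 1.** *For every $b$ there are $B,C$ such that, for $N=n$, $t=0$, $T=n^C$ and large $n$:*

*(i) $E\alpha_T\le n^{-b}$ if $\gamma\ge B\log n/n$;*

*(ii) $E\alpha^{\rm ev}_T\le n^{-b}$ if $\gamma=0$.*

Theorem 1 follows from (ii) with $a=1$ and Markov's inequality. We first prove the proposition, and then Theorems 2 and 3.

### Contraction on the Tree

Let $\nu$ be a law on $[-1,1]$. In the *star experiment*, $\sigma_0$ is a uniform sign. We observe its hints and a Poisson process of pairs $(s,z)$ with intensity $ad_s(1+\theta_sz\sigma_0)\nu(dz)$. Let $\mu=\mathcal T\nu$ be the law of the posterior mean $y$ of $\sigma_0$. For $|x|<1$ and $|z|\le1$, put
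$$f_\mu(x)=\int\frac{1-y^2}{1+xy}\,d\mu,\qquad g_\nu(x)=\int\frac{y^2}{1-x^2y^2}\,d\nu,\qquad \Gamma_\mu(z)=\sum_s\frac{ad_s\theta_s^2f_\mu(\theta_sz)}{1-\theta_s^2z^2}.$$
Let $\mathrm{KL}(x\|x')$ be the divergence between signs with means $x$ and $x'$, and write $y\oplus x=(y+x)/(1+xy)$. Differentiation in $x'$ verifies
$$\sum_sad_s\int(1+\theta_sxy)\,\mathrm{KL}(y\oplus\theta_sx\,\|\,y\oplus\theta_sx')\,d\mu=\int_x^{x'}(z-x)\Gamma_\mu(z)\,dz. \tag{4}$$
Also, $\mathrm{KL}(x\|x')=\int_x^{x'}(z-x)(1-z^2)^{-1}dz$.

Call $(a,\gamma,\nu)$ *admissible* if $(a,\gamma)\in\mathcal P$, $\nu$ is symmetric, $g_{\mathcal T\nu}\le g_\nu$, and either $a\lambda<1$ or $\nu\ne\delta_0$.

**Lemma 1.** *There is $\rho_0<1$ such that $(1-z^2)\Gamma_{\mathcal T\nu}(z)\le\rho_0$ for all admissible triples and all $|z|\le1$.*

*Proof.* The law $\mu=\mathcal T\nu$ is symmetric, so $f_\mu(x)=1-(1-x^2)g_\mu(x)\le1$, and $f_\mu$ increases with $|x|$.

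Give $\sigma_0$ prior mean $x$. The minimum mean squared error in the star experiment is then $(1-x^2)f_\mu(x)$. Let $Z$ be the sum of $\theta_sz/(1+x\theta_sz)$ over the points and of $\beta z/(1+x\beta z)$ over the hints. The Poisson moment formulas give $E(Z\mid\sigma_0)=(\sigma_0-x)\mathcal I$ and $E\,\mathrm{Var}(Z\mid\sigma_0)=\mathcal I$, where
$$\mathcal I=\sum_sad_s\theta_s^2g_\nu(\theta_sx)+\frac{\gamma\beta^2}{1-\beta^2x^2}.$$
The best affine estimator based on $Z$ has error $(1-x^2)/\{1+(1-x^2)\mathcal I\}$. Comparing the two errors yields
$$\mathcal I\,f_\mu(x)\le g_\mu(x)\le g_\nu(x). \tag{5}$$
If $\mathcal I>0$, the first inequality is strict, because that estimator is unbounded and so is not the posterior mean.

Comparing integrands shows that $g_\nu(\theta x)\ge g_\nu(x)(1-x^2)/(1-\theta^2x^2)$. Also $f_\mu(\theta x)\le f_\mu(x)$. Hence (5) gives $(1-x^2)\Gamma_\mu(x)<1$ when $a\lambda\ge1$. When $a\lambda<1$, the left side is at most $a\lambda$. At $x=\pm1$ it vanishes.

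The function $\Gamma_{\mathcal T\nu}(z)$ is jointly continuous in $(a,\gamma,\nu,z)$ for the weak topology. It therefore suffices to check that the admissible set is closed. Suppose a limit has $\nu=\delta_0$ and $a\lambda\ge1$. Then $g_\mu\le g_\nu$ forces $\gamma=0$, so $a\lambda>1$. But (5) at $x=0$ gives $g_\nu(0)\ge1-1/(a\lambda)$ along the sequence, a contradiction. ∎

Consider the Galton–Watson tree with Poisson$(ad_s)$ children of type $s$. A child of type $s$ copies its parent's label with probability $(1+\theta_s)/2$. Vertices carry hints and are pinned with probability $\tau$.

Let $m_R^-$ be the posterior mean of the root given the tree and the hints and pins at depths less than $R$. Let $m_R^+$ be the posterior mean when the labels at depth $R$ are also given. Write $\nu_R^\pm$ for their laws and $q_R^\pm$ for their second moments. The limit $m^-_\infty$ exists by martingale convergence.

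We have $\nu^\pm_{R+1}=(1-\tau)\mathcal T\nu_R^\pm+\tau\,\mathrm{Unif}\{\pm1\}$. The integrand of $g_\nu$ is convex and largest at $\pm1$. Thus $\nu_R^+$ is admissible, and so is $\nu_\infty^-$ when $\tau>0$.

**Lemma 2.** *If $\tau>0$, then $0\le q_R^+-q_\infty^-\le2\rho_0^R$.*

*Proof.* Put $I_R=E\,\mathrm{KL}(m_R^+\|m_\infty^-)$, so $I_0\le\log2$. For an unpinned root, reveal the depth-$(R+1)$ labels below each child independently with probability $u$. Let $H(u)$ be the conditional entropy of the root, and let $\mu_u$ be the law of its posterior mean. Differentiating the Poisson intensity and using (4) gives
$$-H'(u)=E\int_{m_R^+}^{m_\infty^-}(z-m_R^+)\Gamma_{\mu_u}(z)\,dz .$$
The integrand of $f_\mu$ is concave in $y$, so $\Gamma_{\mu_u}\le\Gamma_{\mu_0}$. Since $\mu_0=\mathcal T\nu_\infty^-$, Lemma 1 gives $I_{R+1}\le H(0)-H(1)\le\rho_0I_R$. Pinsker's inequality finishes the proof. ∎

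By continuity, we can fix $\vartheta,\rho\in(0,1)$ such that
$$(1-\vartheta^2z^2)\Gamma_{\mathcal T\nu}(z)\le\rho\qquad(|z|\le1) \tag{6}$$
on a neighborhood of the admissible triples, including nonsymmetric $\nu$. Define
$$D(x,x')=\int_x^{x'}\frac{z-x}{1-\vartheta^2z^2}\,dz=\vartheta^{-2}\mathrm{KL}(\vartheta x\|\vartheta x').$$
On $[-1,1]^2$, the function $D$ is convex, satisfies $(x-x')^2/2\le D\le \mathrm{KL}$, and equals $(x-x')^2$ times a smooth positive function.

### Static Properties of the Posterior

We use a standard law of large numbers. Take a bounded function of the fixed-radius neighborhood of a vertex, including labels, hints and pins. Except with probability $Ce^{-cn}$, its average over the vertices is within any fixed tolerance of its tree expectation at $\tau=t/N$.

To see this, note that the mean converges by the usual branching process coupling. For concentration, generate the edges by thinning a Poisson number of independent uniform candidate edges. Set the function to zero on neighborhoods containing a candidate degree above a large constant. The average then has bounded differences $C/n$, and McDiarmid's inequality applies. The same argument bounds the fraction of discarded vertices.

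Let $\zeta$ be $N^{-1}$ times the largest eigenvalue of the posterior covariance matrix. Thus
$$N^{-1}\sum_j\mathrm{Cov}(g,\sigma_j)^2\le\zeta\,\mathrm{Var}(g)\quad\text{for all }g. \tag{7}$$

**Lemma 3.** *Fix $\epsilon>0$. From the data and auxiliary randomness one can define sets $B_j$ of bounded size, a vector $p\in[-1,1]^N$, a partition $\mathcal V$ of the vertices into boundedly many cells, and numbers $x_V$, with the following properties. Here $\Pi_j$ is conditional expectation given the labels outside $B_j$, $m_j^+=\Pi_j\sigma_j$, and $\varsigma$ is the sign of $\langle p,\sigma\rangle$, with ties broken by $\sigma_1$. The constants depend on $\epsilon$.*

*(a) Always, $\pi\{(f-\Pi_jf)^2\}\le C\mathcal E(f)$, and $\pi(|\langle v,\sigma-m^+\rangle|>\epsilon)\le2e^{-cn}$ for each $v\in[-2,2]^N$.*

*(b) With probability at least $1-Ce^{-cn}$, $\|m^+-\varsigma p\|\le\epsilon$.*

*(c) With probability at least $1-Ce^{-c\gamma n}$, all of the following hold: $\|m^+-m\|\le\epsilon$; $\zeta\le\epsilon$; $a\|m-m^\circ\|\le\epsilon$ for some $m^\circ\in[-1,1]^N$ that is constant on cells; and (6) holds with $aN/n$ in place of $a$ and with $\nu$ the empirical law of the $m_j$.*

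*(d) For $\Lambda\le\sqrt n$,*
$$P\Big(\max_{V\in\mathcal V}|\langle1_V,\sigma\rangle-x_V|>\sqrt{\Lambda/n}\Big)\le Ce^{-c\Lambda}+Ce^{-c\gamma n}.$$

*Proof.* Take $\epsilon'$ small relative to $\epsilon$. Choose $R$ with $2\rho_0^R\le\epsilon'$, and put $q=q_R^+(a,\gamma,t/N)$. Choose $\Delta$ so that, with tree probability at least $1-\epsilon'$, all degrees within distance $R$ of the root are at most $\Delta$. If this degree condition holds at $j$, let $B_j$ be the vertices at distance less than $R$ from $j$. Otherwise let $B_j=\varnothing$.

*Part (a).* The conditional law on $B_j$ is within a constant factor of a product measure, which gives the first bound.

For the second we follow Chatterjee (2007). Let $X=\langle v,\sigma-m^+\rangle$. Changing the labels in $B_j$ changes boundedly many terms $\sigma_i-m_i^+$ by $O(1)$, and the others by $O(1/n)$. So it changes $X$ by at most $C/N$. Since $\Pi_j(\sigma_j-m_j^+)=0$, we obtain $\pi(Xe^{uX})\le(Cu/N)\pi(e^{uX})$ for $0\le u\le N$. Integrating gives the tail bound, for any fixed tolerance.

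*The law of $m^+$.* If $B_j\neq\varnothing$ and the neighborhood is a tree, then $m_j^+$ differs from its tree value by $O(|\langle1,\sigma\rangle|+1/n)$. Hence, except with probability $Ce^{-cn}$, the empirical law of $m^+$ is within Wasserstein distance $O(\epsilon')$ of $\nu_R^+$. In particular, $\|m^+\|^2\le q+O(\epsilon')$.

*The vector $p$.* We construct $p$ such that, except with probability $Ce^{-cn}$,
$$\|\sigma-\varsigma p\|^2\le1-q+O(\epsilon'). \tag{8}$$
There are three cases. If $q\le20\epsilon'$, take $p=0$. Otherwise, if $a$ is below a small constant $a_*\le\epsilon$, let $p_j$ be the posterior mean given only the hints and pin at $j$. Continuity of $q_R^+$ at $a=0$ gives (8), with $\varsigma=1$. In these two cases use a single cell and $x_V=0$. Then (d) is Hoeffding's inequality.

In the remaining case, hold out two random groups of edges and one of hints. Each group has a fraction $\eta_0$, so small that thinning the data and changing $\tau$ by at most $\eta_0$ alter $q_R^+$ by at most $\epsilon'$. Given $\sigma$, the groups are independent of each other and of the retained data. From the counts $A'$ of network 1 in one edge group, form
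$$\hat B(v,v')=\frac{n}{\eta_0ad_1\theta_1N^2}\sum_{j<k}\Big(A'_{jk}-\frac{\eta_0ad_1}n\Big)(v_jv'_k+v_kv'_j). \tag{9}$$
For fixed $v,v'\in[-1,1]^N$ and $x\le1$, Bernstein's inequality gives
$$P\{|\hat B(v,v')-\langle v,\sigma\rangle\langle v',\sigma\rangle|>x\}\le Ce^{-cnx^2}.$$

Choose $\eta_1\le\eta_0/2$ so small that a union bound over $2^{\eta_1n+1}$ vectors estimates each $|\langle v,\sigma\rangle|$ within $\epsilon'/2$. For every guess of the unpinned labels among the first $\lceil\eta_1N\rceil$ vertices, compute the tree estimates $m^-_{R'}$ from the retained data, treating the guess as pins.

By Lemma 2 and compactness, a fixed $R'$ makes the correct guess achieve squared error at most $1-q+4\epsilon'$. Use the first edge group to select the candidate $p$ with the smallest estimated value of $\|p\|^2-2|\langle p,\sigma\rangle|$. Its error is at most $1-q+6\epsilon'$. This proves (8), and it also gives $|\langle p,\sigma\rangle|\ge\epsilon'$.

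Let $\hat\varsigma$ be the sign of $\sum zp_j$ over the held-out hints. By Bernstein's inequality, $\hat\varsigma=\varsigma$ except with probability $Ce^{-c\gamma n}$. Form the cells by rounding $p_j$ to multiples of $\epsilon'$. With the second edge group, put
$$x_V=\hat B(1_V,\hat\varsigma p)\big/\max\{\hat B(p,p),\epsilon'^2\}^{1/2}.$$
This gives (d). In the first two cases, set $\hat\varsigma=1$.

*Parts (b) and (c).* The identity
$$\|m^+-\varsigma p\|^2=\|m^+\|^2+\|\sigma-\varsigma p\|^2-1+2\varsigma\langle\sigma-m^+,p\rangle,$$
together with (8) and (a), bounds the left side by $O(\epsilon')$. This proves (b).

The vector $\hat\varsigma p$ is determined by the data and the auxiliary randomness, and $m=\pi(m^+)$. By Markov's inequality, $\|m-\hat\varsigma p\|^2$ and $\pi\|m^+-m\|^2$ are therefore $O(\epsilon')$, except with probability $Ce^{-c\gamma n}$. In particular, the empirical law of $m$ is close to the admissible law $\nu_R^+$.

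Finally, $\mathrm{Cov}(\sigma_j,\sigma_k)=\mathrm{Cov}(\sigma_j,m_k^+)$ for $j\notin B_k$. The Frobenius bound gives $\zeta^2\le\pi\|m^+-m\|^2+C/N$, which completes (c). ∎

### Measuring the Memory of the Chain

Put $K_T=(I+T\mathcal L)^{-1}$. This is a reversible Markov kernel: it runs the sampler for an exponential time of mean $T$. Define
$$Q_T(f,g)=\mathrm{Cov}(f,g)+T\mathcal E(f,g),\qquad [g]_T=\sup\{\mathrm{Cov}(f,g):Q_T(f)\le1\},$$
where $Q_T(f)=Q_T(f,f)$. The seminorm $[g]_T$ decreases in $T$. We have $Q_T(f,K_Tg)=\mathrm{Cov}(f,g)$, and hence
$$\mathrm{Var}(K_Tg)\le Q_T(K_Tg)=[g]_T^2\le\mathrm{Var}(g).$$
The spectral theorem gives, for $L\ge1$,
$$[g]_{LT}^2\le\frac2L[g]_T^2+4\,\mathrm{Var}(K_Tg). \tag{10}$$

The variance and each term of $\mathcal E$ are minima of linear functionals of $\pi$. This has two consequences.

- If $\pi'\le B\pi$, then $\mathcal E'\le B\mathcal E$ and $Q_T'\le BQ_T$.
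- If $\pi^Z$ is the posterior after an additional observation $Z$, then $E_Z\mathcal E^Z(f)\le\mathcal E(f)$ and $E_ZQ^Z_T(f)\le Q_T(f)$.

We track three quantities:
$$\mathsf s_T=\frac1N\sum_j[\sigma_j]_T^2,\qquad \mathsf e_T=\frac1N\sum_j\pi\{D(K_T\sigma_j,m_j)\},\qquad \mathsf o_T=\sup_{\|g\|_\infty\le1}[g]_T^2 .$$
All three decrease in $T$. For $\mathsf e_T$, use Jensen's inequality and the identity $K_{T'}=\{\frac T{T'}I+(1-\frac T{T'})K_{T'}\}K_T$ for $T'\geq T$.

Let $r=K_T\sigma-m$. Lemma 3(a) gives $[\sigma_j-m_j^+]_T^2\le C/T$. Writing $r=K_T(\sigma-m^+)+K_T(m^+-m)$ and using Lemma 3(c), we get
$$E\,\pi(\|r\|>3\epsilon)\le C(T^{-1}+e^{-c\gamma n}). \tag{11}$$

**Weights.** Let $c_0>0$ be a constant for which Lemma 3(d) holds with $e^{-c_0\Lambda}$, and small enough for the corresponding Hoeffding bounds on $\langle1,\sigma\rangle$. Fix $\delta\in(0,1/2)$ and constants $\Theta,B_0$. Set
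$$\Lambda_t=B_0e^{\Theta t/n}\log n,\qquad w_t=e^{c_0\Lambda_t/2}.$$
For a nonnegative statistic $X$ of a system, put
$$\mathbb A_NX=\sum_{t=0}^N\ \sum_{0\le h\le\sqrt n}w_t(1-\delta)^h\,E_{(a,\gamma+h/n,N,t)}X,\qquad \mathcal O_T=\mathbb A_N\Big(\frac{\Lambda_t}n\mathsf o_T\Big).$$
The expectation includes any auxiliary randomness. We omit the subscript $N$ when it is fixed. The symbol $\mathcal R$ denotes a remainder bounded by a constant times
$$n^2\big\{w_n(T^{-1}+e^{-c\gamma n}+e^{-c\sqrt n})+e^{-c_0\Lambda_0/2}\big\}.$$

From here through Lemma 6, $C$ and $C_k$ do not depend on $\epsilon$, $\delta$ or the time ratio $L$. Constants $C_*$ may depend on these, but not on $\Theta$ or $B_0$. Put $\epsilon_*=\delta+\sqrt\epsilon+1/L$.

Splitting a function $g$ at the level $\sqrt{\Lambda_t/n}$ gives
$$[g]_T^2\le\frac{2\Lambda_t}n\mathsf o_T+2\|g\|_\infty^2\,\pi\big(|g|>\sqrt{\Lambda_t/n}\big). \tag{12}$$

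Below, $J_1,J_2,\dots$ are independent uniform vertices, with repeats allowed, and $\bar\sigma_j=\sigma_j-m_j$.

**Lemma 4.** *Let $F$ be a function of $\sigma_{J_1},\dots,\sigma_{J_k}$ with $|F|\le1$. It may depend on the data and on $J_1,\dots,J_k$. Then $\mathbb A[F]_T^2\le k^3\mathbb A\mathsf s_T$.*

*Proof.* Reveal the labels in order, and let the superscript $(i)$ refer to the posterior given the first $i-1$ of them. The martingale differences of $F$ are $c_i(\sigma_{J_i}-m^{(i)}_{J_i})$, where $|c_i|\le1$ depends on the earlier labels.

By Cauchy–Schwarz and $\pi\{Q_T^{(i)}(f)\}\le Q_T(f)$, the $i$th difference has squared seminorm at most $\pi\{([\sigma_{J_i}]_T^{(i)})^2\}$. Conditionally on the number of new pins, the $i$th system is a relabeled system with between $t$ and $t+k-1$ pins. Since $w_t$ increases, each difference contributes at most $k\mathbb A\mathsf s_T$. The triangle inequality completes the proof. ∎

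The next lemma shows that a product of centered labels retains much less memory than a single label.

**Lemma 5.** *For fixed $k\ge2$,*
$$\mathbb A[\bar\sigma_{J_1}\cdots\bar\sigma_{J_k}]_{LT}^2\le C_k\epsilon_*\,\mathbb A\mathsf s_T+\mathcal R .$$

*Proof.* Write $M_j=K_T\sigma_j$ and $r_j=M_j-m_j$.

*Step 1: adding hints barely changes $M_j$.* Let $Z$ consist of a Poisson$(N/n)$ number of additional hints at uniform vertices. This raises $h$ by one. Put $\ell=d\pi^Z/d\pi\le C^{|Z|}$, and let $M_j^Z$ be the analogue of $M_j$ under $\pi^Z$. Then
$$G_j^Z:=Q_T^Z(M_j^Z-M_j)=([\sigma_j]^Z_T)^2-2\mathrm{Cov}^Z(M_j,\sigma_j)+Q^Z_T(M_j).$$
By the law of total covariance and $E_ZQ^Z_T\le Q_T$,
$$E_ZG_j^Z\le E_Z([\sigma_j]^Z_T)^2-[\sigma_j]_T^2+2E_Z\{\mathrm{Cov}(\ell,M_j)\mathrm{Cov}(\ell,\sigma_j)\}.$$

We have $|\mathrm{Cov}(\ell,M_j)|\le[\ell]_T[\sigma_j]_T$. By (7), the last term averaged over $j$ is at most $\sqrt\zeta\,E_Z\{C^{1+|Z|}([\ell]_T^2+\mathsf s_T)\}$. Lemmas 3(c) and 4 bound its $\mathbb A$-average by $C\sqrt\epsilon\,\mathbb A\mathsf s_T+\mathcal R$.

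The first two terms telescope in $h$, leaving at most $2\delta\,\mathbb A\mathsf s_T+\mathcal R$. Therefore
$$\mathbb A\,E_ZG^Z_{J_1}\le C\epsilon_*\mathbb A\mathsf s_T+\mathcal R. \tag{13}$$

*Step 2: replacing $\sigma_{J_1}$ by $M_{J_1}$.* Consider $k-1$ hints placed at $J_2,\dots,J_k$, with prescribed values. Relative to uniform locations, this configuration has probability at least $c_k>0$ under the law of $Z$. Since $G_j^Z\ge0$, (13) holds for it with a factor $C_k$.

For $f$ with $\pi(f)=0$, the identity $\mathrm{Cov}^Z(f,\sigma_j)=Q_T^Z(f,M_j^Z)$ gives
$$\mathrm{Cov}\{f,\ell(\sigma_j-M_j)\}=Q^Z_T(f,M^Z_j-M_j)+T\mathcal E^Z(f,M_j)+\mathrm{Cov}(f,\ell)\,\mathrm{Cov}\{(I-K_T)\ell,\sigma_j\}.$$
Suppose $Q_{LT}(f)\le1$. The squares of the three terms are at most
$$C_kG_j^Z,\qquad C_kL^{-1}[\sigma_j]_T^2,\qquad [\ell]_T^2\,\mathrm{Cov}\{(I-K_T)\ell,\sigma_j\}^2.$$
Average over $j=J_1$, using (13) for the first, and (7) and Lemma 4 for the third.

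The product $\bar\sigma_{J_2}\cdots\bar\sigma_{J_k}$ is a linear combination of the $2^{k-1}$ functions $\ell$, with coefficients bounded by $C_k$. Thus $(\sigma_{J_1}-M_{J_1})\bar\sigma_{J_2}\cdots\bar\sigma_{J_k}$ obeys the claimed bound.

*Step 3: the remaining product.* Put $\phi=\prod_{i\ge3}\bar\sigma_{J_i}$. What remains is
$$\phi\,r_{J_1}(m^+_{J_2}-m_{J_2})+\phi\,r_{J_1}(\sigma_{J_2}-m_{J_2}^+).$$
Averaged over the indices, the squared $L^2(\pi)$ norm of the first term is at most $C_k\pi(\|r\|^2\|m^+-m\|^2)$. Lemma 3(c) applies, together with $\pi\|r\|^2\le\mathsf s_T$.

For the second term, suppose that $J_3,\dots,J_k\notin B_{J_2}$, and write $\Pi=\Pi_{J_2}$. Its covariance with a centered $f$ equals
$$\pi\big\{\phi\,(fr_{J_1}-\Pi f\,\Pi r_{J_1})(\sigma_{J_2}-m^+_{J_2})\big\}.$$
Since $\mathcal E(f)$ and $\mathcal E(r_{J_1})$ are at most $1/T$, Lemma 3(a) bounds this by $C_*/\sqrt T$.

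The excluded indices have probability $O(1/n)$, independently of $J_1$. They contribute at most $\epsilon\,\mathsf s_T$ for large $n$. ∎

### The Cavity Recursion

Put $\chi_T=[\sigma_{t+1}]_T^2/\mathrm{Var}(\sigma_{t+1})$, and set $\chi_T=0$ if all vertices are pinned.

**Lemma 6.** *For every $\eta>0$, all sufficiently small $\epsilon,\delta$ and all sufficiently large $L$,*
$$\mathbb A_{N+1}\mathsf e_{L^2T}\le(\rho+\eta)\mathbb A_N\mathsf e_T+\eta\,\mathbb A_N\mathsf s_T+C_*\mathcal O_T+\mathcal R, \tag{14}$$
$$\mathbb A_{N+1}\chi_{L^2T}\le C_*(\mathbb A_N\mathsf s_T+\mathcal O_T)+\mathcal R. \tag{15}$$

*Proof.* Pinned vertices contribute zero to $\mathsf e$. By exchangeability, it suffices to study one unpinned vertex, called $0$, in the system with $N+1$ vertices. Deleting it leaves a system with $N$ vertices and posterior $\pi$. Tildes refer to the larger system, and $m_0=\tilde\pi(\sigma_0)$.

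Let $E_0$ refer to a reference law for the edges and hints at $0$. Under it, edges of type $s$ to vertex $j$ have Poisson mean $ad_s/n$, and hints of each sign have half the hint intensity as their mean. Given the number $k$ of edges, their endpoints $J_1,\dots,J_k$ are independent and uniform.

Let $\psi(x)=(a\kappa/n)\sum_jx_j$. Given $\sigma$ and $\sigma_0=\pm1$, the likelihood ratio with respect to $E_0$ is
$$W_\pm(\sigma)=e^{\mp\psi(\sigma)}\prod_{\text{hints}}(1\pm\beta z)\prod_{i\le k}(1\pm\theta_{s_i}\sigma_{J_i}).$$
Thus $\tilde\pi(\pm,\sigma)\propto\pi(\sigma)W_\pm(\sigma)$. Let $\hat W_\pm(x)$ be the same expression evaluated at $x\in[-1,1]^N$, but with the exponent frozen at $\psi(m)$. Write $W=(W_+,W_-)$ and $[W]^2=[W_+]^2+[W_-]^2$.

The symbol $\Xi$ denotes $C^{1+k+\#\text{hints}}$, with $C$ allowed to change from line to line. It has finite expectation under $E_0$. Both $W_\pm$ and $1/W_\pm$ are at most $\Xi$, as is the density of the true law of the edges and hints.

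We have $|W-\hat W(\sigma)|\le\Xi\{|\langle1,\sigma\rangle|+\pi|\langle1,\sigma\rangle|\}$. Both terms in braces are sub-Gaussian on the scale $n^{-1/2}$. Hence (12) and Lemma 4 give
$$\mathbb AE_0\,\Xi[W-\hat W(\sigma)]_T^2\le C_*\mathcal O_T+\mathcal R,\qquad \mathbb AE_0\,\Xi[W]_T^2\le C\mathbb A\mathsf s_T+C_*\mathcal O_T+\mathcal R. \tag{16}$$

*Step 1: comparing the two chains.* Let $K=K_{LT}$ in the smaller system. Draw $(\sigma_0,\sigma)\sim\tilde\pi$, and then $\omega\sim K(\sigma,\cdot)$. Put $\mathbf u=KW(\omega)$ and $\mathbf v=\pi(W)$. By reversibility,
$$y(\omega):=\tilde E(\sigma_0\mid\omega)=\frac{u_+-u_-}{u_++u_-},\qquad m_0=\frac{v_+-v_-}{v_++v_-}.$$
In particular, $\tilde E(y-m_0)^2\le\Xi[W]_{LT}^2$. Let $\bar y=Ky$. We claim that, in the larger system,
$$[\sigma_0-\bar y]_{L^2T}^2\le\Xi\,(L^{-1}[W]_T^2+T^{-1}). \tag{17}$$

Take $f$ with $\tilde Q_{L^2T}(f)\le1$, and let $f_0(\sigma)$ be its average over $\sigma_0=\pm1$. The measure $\tilde\pi$ is within a factor $\Xi$ of $\mathrm{Unif}\otimes\pi$. So both $\tilde\pi\{(f-f_0)^2\}$ and $\mathcal E(f_0)$ are at most $\Xi/(L^2T)$. Replacing $f$ by $f_0$ therefore costs at most $\Xi/\sqrt T$.

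Since $\tilde E(\sigma_0-y\mid\omega)=0$,
$$\tilde\pi\{f_0(\sigma_0-\bar y)\}=\tilde E\big[\{f_0(\sigma)-f_0(\omega)\}\{(\sigma_0-m_0)-(y-m_0)\}\big].$$
The part containing $\sigma_0-m_0$ equals $\pi\{\Psi\,(I-K)f_0\}$, where
$$\Psi=\frac{(1-m_0)W_+-(1+m_0)W_-}{v_++v_-}.$$
By the spectral theorem, $Q_{LT}\{(I-K)f_0\}\le LT\mathcal E(f_0)\le\Xi/L$. So this part is at most $\Xi L^{-1/2}[W]_{LT}$ in absolute value.

For the other part, use Cauchy–Schwarz and $\tilde E\{f_0(\sigma)-f_0(\omega)\}^2\le\Xi LT\mathcal E(f_0)$. This gives the same bound and proves (17).

Since $\mathrm{Var}_{\tilde\pi}(\bar y)\le\Xi[W]_T^2$ and $1/\mathrm{Var}_{\tilde\pi}(\sigma_0)\le\Xi$, inequalities (16) and (17) prove (15).

Next, write $\tilde K\sigma_0=\tilde K\bar y+\tilde K(\sigma_0-\bar y)$, with $\tilde K$ at time $L^2T$. The function $\sqrt D$ is Lipschitz. Applying Jensen's inequality twice gives, for $\eta'\in(0,1)$,
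$$\tilde\pi D(\tilde K\sigma_0,m_0)\le(1+\eta')\tilde ED(y,m_0)+\frac\Xi{\eta'}(L^{-1}[W]_T^2+T^{-1}). \tag{18}$$
The average of $\tilde ED(y,m_0)$ over the true edges and hints at $0$ is $E_0\pi\mathcal B(\mathbf u,\mathbf v)$, where
$$\mathcal B(\mathbf u,\mathbf v)=\frac{u_++u_-}2\,D\Big(\frac{u_+-u_-}{u_++u_-},\frac{v_+-v_-}{v_++v_-}\Big).$$

*Step 2: treating the neighbors as independent.* Put $M=K\sigma$, $r=M-m$, $\hat{\mathbf u}=\hat W(M)$ and $\hat{\mathbf v}=\hat W(m)$. We can write $\sqrt{\mathcal B}=|\Upsilon(\mathbf u,\mathbf v)\cdot(\mathbf u-\mathbf v)|$, where $\Upsilon$ and its Lipschitz constant are bounded by $\Xi$ on the relevant range. Therefore
$$\mathcal B(\mathbf u,\mathbf v)\le(1+\eta')\mathcal B(\hat{\mathbf u},\hat{\mathbf v})+\frac\Xi{\eta'}\mathcal D, \tag{19}$$
where
$$\mathcal D=|(\mathbf u-\mathbf v)-(\hat{\mathbf u}-\hat{\mathbf v})|^2+|\hat{\mathbf u}-\hat{\mathbf v}|^2|\mathbf v-\hat{\mathbf v}|^2.$$

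We always have $\pi\mathcal D\le\Xi\{[W]_T^2+\sum_i\pi(r_{J_i}^2)\}$. By Lemma 4 and (16), the terms with $k>k_0$ contribute at most $t(k_0)\mathbb A\mathsf s_T+C_*\mathcal O_T+\mathcal R$, where $t(k_0)\to0$.

For $k\le k_0$, expand $\hat W(\sigma)=\sum_Ic_IP_I$, where $P_I=\prod_{i\in I}\bar\sigma_{J_i}$ and $|c_I|\le\Xi$. In the first part of $\mathcal D$, the terms with $|I|\le1$ cancel exactly. Three kinds of terms remain:

- $(K-\pi)(W-\hat W(\sigma))$, controlled by (16);
- $(K-\pi)P_I$ with $|I|\ge2$, controlled by Lemma 5;
- $\prod_{i\in I}r_{J_i}$ with $|I|\ge2$, whose mean square is at most $C_k\pi\|r\|^4$ and is controlled by (11).

For the second part of $\mathcal D$, use $|\hat{\mathbf u}-\hat{\mathbf v}|\le\Xi\sum_i|r_{J_i}|$ and
$$|\mathbf v-\hat{\mathbf v}|\le\Xi\Big(\pi|\langle1,\sigma\rangle|+\sum_{|I|\ge2}|\pi P_I|\Big).$$
The first summand is at most $\epsilon$, except with probability $C_*e^{-cn}$. In $r_{J_i}^2(\pi P_I)^2$, average first over an index in $I\setminus\{i\}$. By (7), this produces a factor $C_k\zeta$. Altogether,
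$$\mathbb AE_0\,\Xi\,\pi\mathcal D\le\{t(k_0)+C_{k_0}\epsilon_*\}\mathbb A\mathsf s_T+C_*\mathcal O_T+\mathcal R. \tag{20}$$

*Step 3: the contraction.* Regard $\mathcal B(\hat{\mathbf u},\hat{\mathbf v})$ as a function $\Phi$ of the $k$ numbers $r_{J_1},\dots,r_{J_k}$. Then $\Phi(0)=0$, and its derivatives up to order three are bounded by $\Xi$. Switching on the arguments one at a time gives, with $e_i$ the coordinate vectors,
$$\Phi=\sum_i\Phi(r_{J_i}e_i)+\sum_{i<i'}r_{J_i}r_{J_{i'}}\partial_{ii'}\Phi(0)+O\Big(\Xi\sum_{i\ne i'}r_{J_i}^2|r_{J_{i'}}|\Big).$$
The $E_0$-mean of the error is at most $C\|r\|^3$.

Weighting $E_0$ by $(\hat v_++\hat v_-)/2$ gives exactly the star experiment for the empirical law of $m$, with $aN/n$ in place of $a$. Use the Poisson add-one formula, the bound $D\le\mathrm{KL}$, and then (4) and (6). On the event of Lemma 3(c),
$$E_0\sum_i\Phi(r_{J_i}e_i)\le\frac\rho N\sum_jD(M_j,m_j).$$

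The add-two formula expresses the mean of the cross terms as $N^{-2}\sum_{j,j'}r_jr_{j'}\mathcal K(m_j,m_{j'})$. The kernel $\mathcal K$ and its Lipschitz constant are bounded by $Ca^2$. Replacing $m_j$ by $m_j^\circ$ bounds this mean by
$$C\epsilon\|r\|^2+C\|r\|\sum_{V\in\mathcal V}|\langle1_V,r\rangle|\le C\epsilon\|r\|^2+C_*\sum_{V\in\mathcal V}\langle1_V,r\rangle^2 .$$

Now $\pi(\langle1_V,r\rangle^2)\le[\langle1_V,\sigma\rangle-x_V]_T^2$, and we may assume $|x_V|\le1$. By (12) and Lemma 3(d), these terms contribute at most $C_*\mathcal O_T+\mathcal R$. Using (11) for $\|r\|^3$, we obtain
$$\mathbb AE_0\pi\mathcal B(\hat{\mathbf u},\hat{\mathbf v})\le\rho\,\mathbb A\mathsf e_T+C\epsilon\,\mathbb A\mathsf s_T+C_*\mathcal O_T+\mathcal R. \tag{21}$$

Combine (16) and (18)–(21). Choosing first $\eta'$, then $k_0$, and then $\epsilon,\delta,L$ proves (14). ∎

### Proof of Proposition 1

*Step 1: from single labels to all functions.* Take $|f|\le1$, and reveal $\sigma_{t+1},\dots,\sigma_N$ in order. Let a subscript $u$ refer to the system with $u$ pins. The conditional variance of the next martingale increment of $f$ is
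$$\frac{\mathrm{Cov}_u(f,\sigma_{u+1})^2}{\mathrm{Var}_u(\sigma_{u+1})}\le\chi_{T,u}\{1+T\mathcal E_u(f)\}.$$
Stop when $T\mathcal E_u(f)>1$. Since $\mathcal E_u(f)$ is a nonnegative supermartingale, this happens with probability at most $T\mathcal E(f)$. Hence
$$\alpha_T\le2\sum_{u\ge t}\pi(\chi_{T,u}). \tag{22}$$

The weights satisfy $w_{t+1}-w_t\ge c_0\Theta\Lambda_tw_t/(2n)$, and $w_{t+1}\le2w_t$ for large $n$. It follows that $\sum_{t\le u}w_t\Lambda_t/n\le4w_u/(c_0\Theta)$, and so
$$\mathbb A\Big(\frac{\Lambda_t}n\alpha_T\Big)\le\frac8{c_0\Theta}\,\mathbb A\chi_T. \tag{23}$$

For $|g|\le1$, inequality (1) gives $\mathrm{Var}(K_{LT}g)\le L^{-1}[g]_{LT}^2+\alpha_T$. Together with (10), this yields
$$\mathsf o_{L^2T}\le\frac6L\mathsf o_T+4\alpha_T,\qquad \mathsf s_{LT}\le\frac2L\mathsf s_T+8\mathsf e_T. \tag{24}$$

*Step 2: iteration.* Let $T_l=L^{4l}T_0$ for $0\le l\le l_*$, where $l_*=O(\log n)$. Let $\mathsf E_l,\mathsf S_l,\mathsf O_l$ be the maxima of $\mathbb A_N\mathsf e_{T_l}$, $\mathbb A_N\mathsf s_{T_l}$ and $\mathcal O_{T_l}$ over $n-l_*-1+l\le N\le n$.

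Take $L\ge6/\eta$. Lemma 6, (23) and (24) give
$$\begin{pmatrix}\mathsf E_{l+1}\\ \mathsf S_{l+1}\\ \mathsf O_{l+1}\end{pmatrix}\le\begin{pmatrix}\rho+\eta&\eta&C_*\\ 8&\eta&0\\ 0&C_*/\Theta&\eta+C_*/\Theta\end{pmatrix}\begin{pmatrix}\mathsf E_l\\ \mathsf S_l\\ \mathsf O_l\end{pmatrix}+\mathcal R,$$
with $\mathcal R$ evaluated at $T_0$.

Choose $\eta$ so that the upper left $2\times2$ block has spectral radius below one. This fixes $\epsilon,\delta,L,c_0$ and $C_*$. Then choose $\Theta$ so large that the whole matrix has spectral radius below one.

Given $b$, choose $B_0$ so that $n^2e^{-c_0\Lambda_0/2}\le n^{-b-1}$. The largest weight $w_n$ is now a fixed power of $n$. Choose $B$ large and $T_0$ a large power of $n$, so that $\mathcal R=O(n^{-b-1})$ whenever $\gamma\ge B\log n/n$.

The initial values are polynomially bounded. After $l_*=O(\log n)$ steps, all three quantities are $O(n^{-b-1})$, and $T_{l_*}$ is still polynomial in $n$. Since $w_t\ge1$, inequalities (15) and (22) give $E\alpha_{L^2T_{l_*}}=O(n^{-b-1})$. This proves (i).

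*Step 3: removing the hints.* Let $\gamma=t=0$. Take $B,T$ from (i) with $b+1$ in place of $b$, and let $Z$ be additional hints of intensity $B\log n/n$. For even $f$ with $|f|\le1$,
$$E_Z\mathrm{Var}(f\mid Z)\le T\mathcal E(f)+E_Z\alpha_T^Z. \tag{25}$$

Apply Lemma 3 with a new, small $\epsilon$. Except on data of probability $Ce^{-cn}$, we have $\pi(\|m^+-\varsigma p\|>\epsilon)\le e^{-cn}$. The sign $\varsigma$ is an odd function of $\sigma$, so $\mathrm{Var}(f\mid\varsigma)=\mathrm{Var}(f)$.

Let $\pi'$ be the posterior given $\varsigma$ and at most $2B\log n$ hints. Its density with respect to $\pi$ is polynomially bounded. By Lemma 3(a) and (b), two independent draws from $\pi'$ satisfy $|\langle\sigma-\varsigma p,\sigma'-\varsigma p\rangle|\le C\epsilon$, except with exponentially small probability. Here $C$ is absolute.

The mean square of this inner product is $N^{-2}$ times the squared Frobenius norm of the second moment matrix of $\sigma-\varsigma p$. Hence $\zeta\le C\epsilon$ under $\pi'$. By (7), one more hint at a uniform vertex reduces the expected variance of $f$ by at most a fraction $C\epsilon$, where $C$ depends only on $\beta$.

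There are at most $2B\log n$ hints with probability at least $1/2$. For $\epsilon$ small enough,
$$E_Z\mathrm{Var}(f\mid Z)\ge E\,\mathrm{Var}(f\mid\varsigma,Z)\ge\tfrac12(1-C\epsilon)^{2B\log n}\mathrm{Var}(f)\ge n^{-1}\mathrm{Var}(f).$$
With (25), this gives $E\alpha^{\rm ev}_{nT}\le n^{-b}+Ce^{-cn}$. Since $b$ is arbitrary, (ii) follows, and with it Theorem 1. ∎

### Proof of Theorem 2

The statement about $\nu$ follows from (2) and Theorem 1 with a larger $b$.

For the first statement, suppose that $\mathrm{WP}(T,\alpha)$ holds for even functions. Let $p_u(x,y)=\bar P_u(x,y)/\pi(y)$, which is symmetric and even in each variable. Put $F_u(x)=\sqrt{p_u(x,\cdot)}$, a unit vector in $L^2(\pi)$. The variance and Dirichlet form of $F_u$ are defined by summing over orthonormal coordinates.

The average relative entropy of $\bar P_u(x,\cdot)$ with respect to $\pi$ starts at no more than $n\log2$. It decreases at rate at least $4\mathcal E(F_u)$, because $\mathcal E(g,\log g)\ge4\mathcal E(\sqrt g)$. So for any $T'$, some $u\le T'$ has $\mathcal E(F_u)\le n/T'$.

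Let $g$ be a standard Gaussian vector in $L^2(\pi)$. Apply (1) to the real and imaginary parts of $\exp\{i\,g\cdot F_u(x)\}$, and average over $g$. Two points whose images under $F_u$ are at distance $x_0\le2$ have mean squared difference $2(1-e^{-x_0^2/2})$. This lies between $cx_0^2$ and $x_0^2$. Therefore
$$\mathrm{Var}(F_u)\le C(nT/T'+\alpha).$$

Total variation is bounded by the Hellinger distance, is convex, and decreases in time. Thus
$$\sum_x\pi(x)\|\bar P_{T'}(x,\cdot)-\pi\|_{TV}\le\{2\,\mathrm{Var}(F_u)\}^{1/2}.$$
Theorem 1 and a sufficiently large polynomial $T'$ complete the proof. ∎

### Proof of Theorem 3

Consecutive measures $\pi_{k/n}$ differ by the edges arriving in an interval of length $1/n$. With probability tending to one, every such interval has at most $\log n$ edges. The density ratios are then at most $n^{C_0}$, with $C_0$ independent of $b$.

If $\lambda<1$, each $\pi_a$ is the posterior of a system with $\gamma=0$. Apply Proposition 1(ii), a union bound and (2), and add the errors of the $n$ stages. Assume from now on that $\lambda>1$.

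*Construction of $\xi$.* We use the labeled block model result of Stephan and Massoulié (2022). Suppose the labels of $n'$ vertices are exactly balanced. Suppose each pair independently receives a single edge of type $s$ with probability $d_s'(1+\theta_s\sigma_i\sigma_j)/n'$, and that $\sum_sd'_s\theta_s^2>1$. Then a polynomial-time spectral algorithm returns signs whose absolute overlap with the labels exceeds a positive constant, with probability tending to one.

Choose $a_1<a_2$ and $a_0<1$ with $a_0a_1\lambda>1$. Draw $n$ independent, uniformly ordered subsets of $2\lfloor a_0n/2\rfloor$ vertices. If $\sum_j\sigma_j=O(\sqrt n)$, each is balanced with probability of order $n^{-1/2}$, by Stirling's formula. So one of them is balanced with probability tending to one.

On each subset, keep the pairs having exactly one edge by time $a_1$, and run the spectral algorithm. On a balanced subset, the edge probabilities differ from those of the cited model by $O(n^{-2})$. The squared Hellinger distance is $O(n^{-3})$ per pair, so the total variation distance tends to zero.

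Extend each output by zeros, subtract its mean, and halve it. At least one resulting candidate $v$ has $|\langle v,\sigma\rangle|\ge c$. Using the edges with times in $(a_1,a_2]$, the estimator (9) gives $\langle v,\sigma\rangle^2$ within $O(\sqrt{\log n/n})$ for all candidates. Select the candidate with the largest estimate, and multiply it by $\beta/\{|\theta_1|\hat B(v,v)^{1/2}\}$. For a small fixed $\beta$, this factor is at most one with high probability; otherwise set $\xi=0$. This proves (3).

*Comparison with ideal hints.* Let $\mathcal G$ be the event that (3) holds and $|\langle1,\sigma\rangle|\le\sqrt{\log n/n}$. Its probability tends to one. Fix $a$, and put
$$a'=\max(a,a_2),\qquad \gamma(a)=(1-a')d_1/2 .$$
Condition on $\sigma$, on $\xi$ and on the edges arriving by time $a'$. The counts of hints used in $\pi_a$ are then independent Poisson variables. On $\mathcal G$, the count at $j$ with value $z$ has mean
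$$\frac{(1-a')d_1}{2n}\sum_{k\ne j}(1+\theta_1\sigma_j\sigma_k)\frac{1+z\xi_k}2=\frac{\gamma(a)}2\big\{1\pm\beta z\sigma_j+O(\sqrt{\log n/n})\big\}.$$
The sign is the same for all $j$ and $z$.

These are nearly the hints of a system with labels $\pm\sigma$. The likelihood ratio between the two Poisson families has second moment
$$\exp\sum\frac{(\text{difference of means})^2}{\text{ideal mean}}\le n^{C_1},$$
with $C_1$ independent of $b$. Both signs give the same law to the data of the system. By Cauchy–Schwarz,
$$E\{1_{\mathcal G}\,\alpha_T(\pi_a)\}\le n^{C_1/2}\{2E_{(a,\gamma(a),n,0)}\alpha_T\}^{1/2}. \tag{26}$$

*The annealing path.* The path $(a,\gamma(a))$ omits $(1/\lambda,0)$, because $a_2>1/\lambda$. By Proposition 1(i) and (26), there are $k_*=O(\log n)$ and a polynomial $T$ with the following property. With probability tending to one, all $\pi_{k/n}$ with $k\le n-k_*$ satisfy $\mathrm{WP}(T,n^{-2b-2C_0-4})$.

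By (2), a sufficiently long polynomial run at each of these stages adds an error of at most $2n^{-b-2}$. After them, the state is within $2n^{-b-1}$ of $\pi_{1-k_*/n}$.

With probability tending to one, only $O(\log n)$ edges arrive in the remaining stages. A Gibbs run does not increase the supremum of the density with respect to its own stationary law. So a chain started from $\pi_{1-k_*/n}$ enters the last stage with density at most $n^{b'}$ with respect to $\pi$, for a constant $b'$.

The final random sign commutes with the last Gibbs run. Theorem 2, applied with exponent $\max(b',b+1)$, bounds the last error by $n^{-b-1}$. The total error is at most $3n^{-b-1}\le n^{-b}$. ∎
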